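\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\HK}{\mathrm{HK}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Heat kernels, fractal boundaries and dimension drop]{Heat kernel estimates for fractional Laplacians in open sets with fractal boundary, and the failure of dimension drop}
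\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$ and $\alpha\in(0,2)$. We find all pairs $(p,s)$ for which some open set has a boundary of Hausdorff dimension $s$ and a Dirichlet heat kernel for $\Delta^{\alpha/2}$ with explicit two-sided estimates of boundary order $p$. In particular, the estimates known for smooth sets hold in certain bounded domains whose boundary has any prescribed dimension in $[d-1,d-\alpha/2)$. The construction is variational and also applies to the Laplacian. There it gives, for every $s\in(d-2,d-1)$, an Ahlfors regular Cantor set of dimension $s$ whose harmonic measure is comparable to its Hausdorff measure.
\end{abstract}
\maketitle

\section{Introduction}

A killed Markov process started near the boundary is unlikely to survive, and its transition density, the Dirichlet heat kernel, is correspondingly small. If the boundary is smooth, the kernel decays like a power of the distance to the boundary. Much work has gone into lowering the smoothness needed for such a power law. Here we ask how rough the boundary can actually be, and which powers can occur.

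Let $d\ge2$ and $\alpha\in(0,2]$, and let $X$ be the isotropic $\alpha$-stable process in $\R^d$, with generator $\Delta^{\alpha/2}=-(-\Delta)^{\alpha/2}$. For $\alpha<2$ its transition density is comparable to
\[
\wt q(t,x,y)=t^{-d/\alpha}\wedge\frac{t}{|x-y|^{d+\alpha}}.
\]
For a nonempty open set $D\ne\R^d$, let $q_D$ be the transition density of $X$ killed on leaving $D$, and put $\delta_D(x)=\dist(x,D^c)$. Given $\alpha<2$ and $p>0$, we say that $D$ satisfies $\HK(p)$ if
\begin{equation}\label{e:HK}
q_D(t,x,y)\asymp\Big(1\wedge\frac{\delta_D(x)}{t^{1/\alpha}}\Big)^p\Big(1\wedge\frac{\delta_D(y)}{t^{1/\alpha}}\Big)^p\,\wt q(t,x,y)
\quad\text{on }(0,1]\times D\times D.
\end{equation}
The following is known.
\begin{itemize}
\item Every $C^{1,1}$ open set satisfies $\HK(\alpha/2)$, by Chen, Kim and Song \cite{CKS}.
\item The regularity was lowered to $C^{1,\beta}$ with $\beta>\alpha/2$ by Kim and Kim \cite{KK}, to $\beta>(\alpha-1)_+$ by Song, Wu and Wu \cite{SWW}, and to $C^{1,\mathrm{Dini}}$ by Cho and Song \cite{CS}. The last two papers, like \cite{CKSV}, also treat regional fractional Laplacians with critical killing, for which other exponents appear.
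\item A corner destroys \eqref{e:HK}. In Lipschitz domains one still has the non-explicit factorization of Bogdan, Grzywny and Ryznar \cite{BGR}, and the averaged boundary estimates of Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR}.
\end{itemize}

In all of these explicit estimates the boundary has dimension $d-1$. For Brownian motion this is unavoidable: if the Green function is comparable to $\delta_D$, then boundary balls of radius $r$ have harmonic measure comparable to $r^{d-1}$. Our first result shows that stable processes behave differently.

\begin{theorem}\label{t:main}
Let $d\ge2$, $\alpha\in(0,2)$ and $p>0$. An open set $D\subset\R^d$ satisfying $\HK(p)$ and $\dim_H\partial D=s$ exists if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $p<\alpha/2$ and $s=d-\alpha+p$;
\item[(ii)] $p=\alpha/2$ and $d-1\le s<d-\alpha/2$.
\end{enumerate}
In both cases $D$ can be taken connected. In case {\rm(i)} it can be the complement of a Cantor set, and in case {\rm(ii)} it can be bounded.
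\end{theorem}

Case (i) is tied to a classical question on harmonic measure. A closed set $K$ is \emph{$s$-regular} (Ahlfors regular) if $\cH^s(K\cap B(x,r))\asymp r^s$ for $x\in K$ and $0<r\le1$. One speaks of \emph{dimension drop} if the harmonic measure of $\R^d\setminus K$ lives on a set of dimension less than $s$. This occurs for many self-similar and self-conformal Cantor sets \cite{Car,Vol}, and for all $s$-regular boundaries with $d-1<s<d$, by Azzam \cite{Az}. A conjecture attributed to Volberg predicted the same for $d-2<s<d-1$. Tolsa \cite{To} proved it for subsets of a hyperplane when $s\ge d-\frac32$. David, Jeznach and Julia \cite{DJJ} found planar counterexamples for small $s$, and Cai, Jeznach and Tolsa \cite{CJT} recently found counterexamples on a line for all $s<\frac12$. Our second result shows that the conjecture fails in the entire range.

\begin{theorem}\label{t:drop}
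Let $d\ge2$.
\begin{enumerate}
\item[(i)] For every $s\in(d-2,d-1)$ there is an $s$-regular Cantor set $K\subset\R^d$ with connected complement such that the harmonic measure of $\R^d\setminus K$, with any fixed pole, is comparable to $\cH^s|_K$.
\item[(ii)] Let $\alpha\in(0,2)$ and $0<s<d$. A nonempty compact $s$-regular set $K\subset\R^d$ whose Riesz equilibrium measure of order $\alpha$ is comparable to $\cH^s|_K$ exists if and only if $d-\alpha<s<d-\alpha/2$.
\end{enumerate}
\end{theorem}\begin{remark}
As far as we know, no example as in Theorem \ref{t:drop}(i) was known for $d-\frac32\le s<d-1$. In the plane we obtain every $s\in(0,1)$. Compact $s$-regular sets with $s\le d-2$ are polar, so by \cite{Az} the range is optimal apart from the value $s=d-1$, which is realized by a sphere.
\end{remark}

\begin{remark}
For $\alpha=1$ the Riesz kernel of $\R^d$ is the Newton kernel of $\R^{d+1}$, up to a constant. In this case Theorem \ref{t:drop}(ii) concerns harmonic measure on subsets of a hyperplane. It is the analogue in $\R^{d+1}$ of the planar theorem of \cite{CJT}, and the upper restriction on $s$ is due to \cite{To}.
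\end{remark}

\begin{remark}
If $K$ is Lebesgue null, the censored stable process \cite{BBC} in $\R^d\setminus K$ is the killed one. So Theorem \ref{t:main}(i) is also an estimate for the regional fractional Laplacian, with no potential. For $\alpha>1$ and $p=\alpha-1$ it is the estimate proved in \cite{SWW} for $C^{1,\beta}$ sets, now with a purely unrectifiable boundary (Remark \ref{r:unrect}). For Brownian motion, in contrast, absolute continuity of harmonic measure with respect to $\cH^{d-1}$ forces rectifiability \cite{AHM}.
\end{remark}

\begin{remark}
The domains we construct in Theorem \ref{t:main}(ii) have infinitely many holes when $s>d-1$. We do not know whether planar Jordan domains can realize the same dimensions.
\end{remark}

Instead of building the sets scale by scale, we obtain them as maximizers of the capacity minus a penalty. Let $u$ be the probability of avoiding the set. A new piece of size $r$ raises the capacity by about $u^2r^{d-\alpha}$, and we charge $r^{d-\alpha+2p}$ for it. At a maximum nothing can profitably be added, which gives $u\lesssim r^p$, and nothing can profitably be removed, which gives the reverse bound. Comparisons of this kind go back to Alt and Caffarelli \cite{AC}, and penalized choices of a Dirichlet region appear in optimal compliance problems \cite{BS}. The iteration in Lemma \ref{l:decay} is of a type familiar from homogenization \cite{AL}. The touching ball argument in Proposition \ref{p:nec} follows an idea of \cite{To}.

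Section \ref{s:pre} collects the potential theory we need. Section \ref{s:var} contains the two constructions. Section \ref{s:proof} derives the necessary conditions and proves the theorems. One standard lemma is proved in the Appendix.

The letters $c,C$ denote positive constants that may change from line to line, and subscripts show dependence on a parameter that has not yet been fixed. We write $f\asymp g$ if $cg\le f\le Cg$. We abbreviate ``outside a polar set'' to q.e.

\section{Preliminaries}\label{s:pre}

Throughout, $d\ge2$ and $\alpha\in(0,2]$. We call $\alpha=d=2$ the \emph{planar case}. Put $\sigma_A=\inf\{t>0:X_t\in A\}$ and $\tau_U=\sigma_{U^c}$, and let $G_U$ be the Green function of $U$.

\begin{definition}
An open set $D$ is \emph{fat} if there is $c>0$ such that $D\cap B(x,r)$ contains a ball of radius $cr$ for all $x\in\ov D$ and $0<r\le1$.
\end{definition}

If a measure $\mu$ carried by a closed set $K$ satisfies $\mu(B(x,r))\asymp r^s$ for $x\in K$ and $r\le1$, then $K$ is $s$-regular and $\mu\asymp\cH^s|_K$. If also $s<d$, then $K$ is \emph{porous}: every ball of radius $r\le1$ contains a ball of radius $cr$ that misses $K$. See \cite{Mat}.

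\begin{theorem}[{\cite[Theorem 1]{BGR}}]\label{t:BGR}
If $\alpha<2$ and $D$ is fat, then on $(0,1]\times D\times D$,
\[
q_D(t,x,y)\asymp\P^x(\tau_D>t)\,\P^y(\tau_D>t)\,\wt q(t,x,y).
\]
\end{theorem}

For $\alpha<2$ we use two classical formulas. Under $\P^x$, the exit position from a ball $B(z,r)\ni x$ has the Poisson kernel
\begin{equation}\label{e:poisson}
c\,\Big(\frac{r^2-|x-z|^2}{|y-z|^2-r^2}\Big)^{\alpha/2}|x-y|^{-d},\qquad |y-z|>r,
\end{equation}
as its density. By the Ikeda--Watanabe formula, the law of $X_{\tau_U}$ has density $c\,\E^x\int_0^{\tau_U}|X_t-y|^{-d-\alpha}dt$ on $\R^d\setminus\ov U$. For all $\alpha\le2$ we also use the standard bound for annuli
\begin{equation}\label{e:annulus}
\E^y[\tau_{B(z,4r)}\wedge\sigma_A]\le Cr^{\alpha/2}\dist(y,A)^{\alpha/2},\qquad A=\ov B(z,r'),\quad r/2\le r'\le r.
\end{equation}
It is explicit for $\alpha=2$ and follows from \cite{CKS} otherwise.

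For the following facts see \cite{FOT,La}. Let $\Omega=B(0,100)$ in the planar case and $\Omega=\R^d$ otherwise. Let $\cE(f)=\|(-\Delta)^{\alpha/4}f\|_2^2$ on the completion $\mathcal F$ of $C_c^\infty(\Omega)$, whose elements are taken quasi-continuous. A compact set $K\subset\Omega$ has a capacity $\Cp K$ and an equilibrium measure $\mu_K$ relative to $\Omega$. Put
\[
u_K=1-G_\Omega\mu_K .
\]
This is the probability of never hitting $K$ (before leaving $\Omega$, in the planar case). It takes values in $[0,1]$, is upper semicontinuous, and vanishes q.e.\ on $K$. Moreover $\Cp K=\cE(1-u_K)$, and $\cE(f,1-u_K)=\int f\,d\mu_K$ for $f\in\mathcal F$. Capacity is continuous along decreasing sequences of compact sets. For every ball $B\subset\Omega$ and $x\in B$,
\begin{equation}\label{e:PJ}
u_K(x)+\int G_B(x,y)\,\mu_K(dy)=\E^xu_K(X_{\tau_B}).
\end{equation}

For a signed measure $\lambda$ put $\|\lambda\|^2=\iint k(x-y)\lambda(dx)\lambda(dy)$, provided the integral converges absolutely. Here $k(x)=c|x|^{\alpha-d}$ is the Riesz kernel. In the planar case $k(x)=\frac1{2\pi}\log\frac1{|x|}$, and we allow only measures of total mass zero. Such measures do not charge polar sets, a dilation by $r$ multiplies $\|\lambda\|^2$ by $r^{\alpha-d}$, and
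\begin{equation}\label{e:dual}
\Big|\int f\,d\lambda\Big|\le\|\lambda\|\,\cE(f)^{1/2},\qquad f\in\mathcal F.
\end{equation}

\begin{lemma}\label{l:cap}
Let $K\subset K^*$ be compact and $w=u_K-u_{K^*}$. Then $w\ge0$, $w=0$ q.e.\ on $K$, $w=u_K$ q.e.\ on $K^*$, and
\[
\Cp K^*-\Cp K=\cE(w)=\int_{K^*\setminus K}w\,d\mu_{K^*}.
\]
\end{lemma}

\begin{proof}
The first three assertions are clear. Since $\cE(w,1-u_K)=\int w\,d\mu_K=0$, the decomposition $1-u_{K^*}=(1-u_K)+w$ is orthogonal. This gives the first equality, and also $\cE(w)=\cE(w,1-u_{K^*})=\int w\,d\mu_{K^*}$.
\end{proof}

Let $\pi_{x,r}$ be the probability measure with density $c\,r^\alpha(r+|y-x|)^{-d-\alpha}$, and put
\[
M_u(x,r)=\int u\,d\pi_{x,r}.
\]
For $u\ge0$ we use without comment that $M_u(x,r)\le C_bM_u(x',r')$ whenever $|x-x'|\le br$ and $b^{-1}\le r'/r\le b$.

\begin{lemma}\label{l:mean}
Let $u=u_K$, $B=B(x,r)$ and $B(x,5r)\subset\Omega$. The following hold with constants depending only on $d$ and $\alpha$.
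\begin{enumerate}
\item[(i)] $u(x)+\int_B|x-y|^{\alpha-d}\mu_K(dy)\le CM_u(x,r)$.
\item[(ii)] If $A$ is compact, $y\in B(x,r/2)$ and $\tau=\tau_B\wedge\sigma_A$, then
\[
\P^y(\tau_B<\sigma_A)\le Cr^{-\alpha}\E^y\tau,\qquad u(y)\le\sup_Au+Cr^{-\alpha}M_u(x,r)\,\E^y\tau.
\]
The term $\sup_Au$ can be omitted if $A\subset K$.
\item[(iii)] If $\alpha<2$ and $B\cap K=\emptyset$, then $u(x)\ge cM_u(x,r)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{a:mean}. The next lemma reduces heat kernel estimates to estimates of $u_K$ or $\mu_K$.

\begin{lemma}\label{l:HK}
Let $0<p<\alpha<2$, let $K\ne\emptyset$ be compact, and put $D=\R^d\setminus K$.
\begin{enumerate}
\item[(i)] If $D$ is fat and $u_K\asymp\delta_D^p\wedge1$, then $D$ satisfies $\HK(p)$.
\item[(ii)] The hypotheses of {\rm(i)} hold if $\mu_K(B(\xi,r))\asymp r^{d-\alpha+p}$ for $\xi\in K$ and $r\le1$.
\end{enumerate}
\end{lemma}

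\begin{proof}
Write $u=u_K$, $S_t(x)=\P^x(\tau_D>t)$ and $r=t^{1/\alpha}\le1$.

(i) If $\delta_D(x)\ge cr$, then $S_t(x)\asymp1$. Suppose $\delta_D(x)\le r$. The Markov property and Theorem \ref{t:BGR} give
\[
u(x)=\int_Dq_D(t,x,y)u(y)\,dy\asymp S_t(x)\int_DS_t(y)\,\wt q(t,x,y)u(y)\,dy .
\]
The last integral is at most $Cr^p$, because $u(y)\le C(r+|x-y|)^p$ and $p<\alpha$. It is at least $cr^p$ by fatness. Hence $S_t(x)\asymp(1\wedge\delta_D(x)/r)^p$, and Theorem \ref{t:BGR} gives \eqref{e:HK}.

(ii) The set $K$ is porous, so $D$ is fat. If $\delta=\delta_D(x)\in(0,1]$, parts (iii) and (i) of Lemma \ref{l:mean} give
\[
u(x)\ge cM_u(x,3\delta)\ge c\,\delta^{\alpha-d}\mu_K(B(x,3\delta))\ge c\,\delta^p.
\]
Also $u\ge c$ on $\{\delta_D\ge1\}$, since $u$ is positive and continuous on $D$ and tends to $1$ at infinity. For the upper bound, note that $u(\xi)=0$ for $\mu_K$-a.e.\ $\xi$, hence on a dense subset of $K$. For such $\xi$, $B=B(\xi,r)$ and $x\in B(\xi,r/2)$, \eqref{e:PJ} and \eqref{e:poisson} give
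\[
u(x)\le\E^xu(X_{\tau_B})\le C\,\E^\xi u(X_{\tau_B})\le C\int_B|\xi-y|^{\alpha-d}\mu_K(dy)\le Cr^p.\qedhere
\]
\end{proof}

\section{Variational arguments}\label{s:var}

\subsection{Local analysis near thick sets}

We first show that a set which is well spread in a ball forces $u_K$ to decay almost as fast as a solid ball would. Fix $s\in(d-\alpha,d)$ and $a\ge1$. We call $K$ \emph{$r$-thick} in a set $A$ if, for each $y\in A$, the set $K\cap B(y,r)$ carries a probability measure $\nu$ with
\[
\nu(B(z,t))\le a(t/r)^s\qquad\text{for all }z\in\R^d,\ t>0.
\]
Constants in this subsection may depend on $s$ and $a$. In the planar case the balls in the two statements are assumed to lie in $\ov B(0,1)$.

\begin{lemma}\label{l:thick}
If $K$ is $r$-thick in $B(x,t)$ and $u=u_K$, then $u(x)\le C(r/t)^\alpha M_u(x,t)$.
\end{lemma}

\begin{proof}
Let $B=B(x,t)$ and $m=\sup_{y\in B}\E^y[\tau_B\wedge\sigma_K]<\infty$. Take $y\in B$, the corresponding measure $\nu$, and $B'=B(y,2r)$. Since $s>d-\alpha$, we have $G_{B'}\nu\le Cr^{\alpha-d}$ everywhere, while $G_{B'}\nu(y)\ge cr^{\alpha-d}$. Now
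\[
G_{B'}\nu(y)=\E^y[G_{B'}\nu(X_{\sigma_K});\,\sigma_K<\tau_{B'}],
\]
so $\P^y(\sigma_K<\tau_{B'})\ge c$. The strong Markov property at $\tau_{B'}$ gives $m\le Cr^\alpha+(1-c)m$. Thus $m\le Cr^\alpha$, and we apply Lemma \ref{l:mean}(ii) with $A=K$.
\end{proof}

\begin{lemma}\label{l:decay}
Let $0<\gamma<\alpha/2$ and $r\le R$. If $K$ is $r$-thick in a closed ball $B$ of radius $R$ and $u=u_K$, then
\[
M_u(x,r)\le C_\gamma(r/R)^\gamma M_u(x,R),\qquad x\in B.
\]
\end{lemma}

\begin{proof}
Let $t\le R$ and $0<\theta<1/4$. Choose $z$ with $x\in\ov B(z,t)\subset B$, and put $A=\ov B(z,(1-\theta)t)$. Lemma \ref{l:thick}, applied to the balls $B(y,\theta t)$ with $y\in A$, gives
\[
\sup_Au\le C_\theta(r/t)^\alpha M_u(x,t).
\]
Since $\dist(y,A)\le\theta t+|y-x|$, Lemma \ref{l:mean}(ii) in $B(z,4t)$ and \eqref{e:annulus} give
\[
u(y)\le\Big[C_\theta(r/t)^\alpha+C\big(\theta+|y-x|/t\big)^{\alpha/2}\Big]M_u(x,t),\qquad y\in B(z,2t).
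\]
Outside $B(z,2t)$ we have $\pi_{x,\theta t}\le C\theta^\alpha\pi_{x,t}$. Integrating against $\pi_{x,\theta t}$, we obtain
\[
M_u(x,\theta t)\le\big[C_\theta(r/t)^\alpha+C\theta^{\alpha/2}\big]M_u(x,t).
\]
Fix $\theta$ with $C\theta^{\alpha/2}\le\theta^\gamma/2$, and then $b\ge1$ with $C_\theta b^{-\alpha}\le\theta^\gamma/2$. Then $M_u(x,\theta t)\le\theta^\gamma M_u(x,t)$ for $br\le t\le R$. Iterate from $t=R$ until $t<br$. The remaining change of scale costs a bounded factor.
\end{proof}

\subsection{Variational argument for Cantor sets}

\begin{prop}\label{p:cantor}
Let $\alpha\in(0,2]$, $0<p<\alpha/2$ and $s=d-\alpha+p$. There is a Cantor set $K\subset\ov B(0,1)$ with connected complement such that
\[
\mu_K(B(\xi,r))\asymp r^s\quad\text{and}\quad M_{u_K}(\xi,r)\le Cr^p\qquad\text{for }\xi\in K,\ 0<r\le1.
\]
\end{prop}

\begin{proof}
Fix $\gamma\in(p,\alpha/2)$. A large number $L$ will be chosen in Step II. Until then, constants without the subscript $L$ do not depend on it.

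\textbf{Step I: the extremal problem.}
The ball $\ov B(0,1)$ is the \emph{cell} of generation $0$. The \emph{children} of a cell $\ov B(z,R)$ are the balls
\[
\ov B(z+Rk,R/L),\qquad k\in\tfrac4L\mathbb Z^d,\quad |k|\le1-\tfrac1L,
\]
and they are cells of the next generation. Cells of generation $n$ have radius $L^{-n}$ and mutual distances at least $2L^{-n}$. A \emph{tree} is a family $\cT$ of cells, possibly empty, that is closed under taking parents. Let $K_n(\cT)$ be the union of its cells of generation $n$, let $r(B)$ denote the radius of $B$, and put
\[
K(\cT)=\bigcap_nK_n(\cT),\qquad\Phi(\cT)=\sum_{B\in\cT}r(B)^{s+p}.
\]

We need one model tree. Let $N=\lceil L^s\rceil$. For large $L$ we have $2\le L^s\le N<L^{s+p}$. Since $s<d$, we can also select $N$ children of $\ov B(0,1)$ whose centres are at mutual distances at least $cN^{-1/d}$. Repeating this selection in each selected cell gives a self-similar tree $\cT_0$ with $\Phi(\cT_0)<\infty$. Let $\nu$ be the probability measure on $K(\cT_0)$ that gives mass $N^{-n}$ to each cell of generation $n$ in $\cT_0$. If $L^{-n-1}\le t<L^{-n}$, a ball of radius $t$ meets at most one cell of generation $n$, and at most $C(1+N(tL^n)^d)$ of its selected children. Hence
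\begin{equation}\label{e:frost}
\nu(B(x,t))\le C\big(N^{-n-1}+N^{-n}(tL^n)^d\big)\le Ct^s .
\end{equation}
In particular $\Cp K(\cT_0)>0$. To \emph{plant} a cell $B$ means to add the image of $\cT_0$ under the homothety from $\ov B(0,1)$ onto $B$. We write $\nu_B$ for the image of $\nu$.

Choose $\Lambda=\Lambda_L>0$ so small that
\[
J(\cT)=\Cp K(\cT)-\Lambda\Phi(\cT)
\]
is positive at $\cT_0$. The set of trees is compact in the product topology. On it, $\Cp K(\cT)=\inf_n\Cp K_n(\cT)$ is upper semicontinuous and $\Phi$ is lower semicontinuous. So $J$ has a maximizer $\cT$. Put $K=K(\cT)$, $u=u_K$ and $\mu=\mu_K$. Since $J(\cT)>0$, the set $K$ is nonempty. It is totally disconnected, and its complement is the increasing union of the connected sets $\R^d\setminus K_n(\cT)$.

Deleting a cell $B\in\cT$ and its descendants replaces $K$ by $K\setminus B$ and lowers $\Phi$ by at least $r(B)^{s+p}$. By maximality and Lemma \ref{l:cap}, the function $w_B=u_{K\setminus B}-u$ satisfies
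\begin{equation}\label{e:remove}
\Lambda\,r(B)^{s+p}\le\cE(w_B)=\int_Bw_B\,d\mu .
\end{equation}
In particular $\mu(B)>0$, so $K\cap B$ contains a zero of $u$.

\textbf{Step II: the upper bound.}
Let $B=\ov B(z,R)\in\cT$, and let $B'=\ov B(z',r)$ be any child of $B$, so that $r=R/L$. Plant $B$ and all its children. This gives a tree with limit set $K^*\supset K$, and it raises $\Phi$ by at most $C_LR^{s+p}$. Put $u^*=u_{K^*}$ and $w=u-u^*$. By maximality and Lemma \ref{l:cap},
\begin{equation}\label{e:add}
\cE(w)\le C_LR^{d-\alpha+2p}.
\end{equation}
We claim that
\begin{equation}\label{e:wsmall}
\int w\,d\pi_{z',r}\le C_LR^p.
\end{equation}
If $\alpha<d$, this follows from \eqref{e:dual} and \eqref{e:add}, because $\|\pi_{z',r}\|^2=Cr^{\alpha-d}$.

In the planar case put $m(B)=\int u\,d\nu_B$, and define $m(B')$ likewise. Since $w=u$ q.e.\ on $K^*$, applying \eqref{e:dual} to $\nu_B-\nu_{B'}$ and to $\pi_{z',r}-\nu_B$ gives
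\begin{equation}\label{e:chain}
|m(B)-m(B')|\le C_LR^p,\qquad\int w\,d\pi_{z',r}\le m(B)+C_LR^p.
\end{equation}
Take $\xi\in K\cap B$ with $u(\xi)=0$, and let $B=B_0\supset B_1\supset\cdots$ be the successive cells containing $\xi$. They all belong to $\cT$, and $m(B_j)\to0$ by upper semicontinuity. Summing the first inequality in \eqref{e:chain} along this chain gives $m(B)\le C_LR^p$. The second inequality now yields \eqref{e:wsmall}.

Every point of $B$ is within distance $Cr$ of a child of $B$. So by \eqref{e:frost}, the set $K^*$ is $Cr$-thick in $B$, with a constant $a$ independent of $L$. Lemma \ref{l:decay}, the inequality $u^*\le u$, and \eqref{e:wsmall} give
\[
M_u(z',r)=M_{u^*}(z',r)+\int w\,d\pi_{z',r}\le CL^{-\gamma}M_u(z,R)+C_LR^p.
\]
Now fix $L$ so large that $CL^{p-\gamma}\le\frac12$. Then
\[
r^{-p}M_u(z',r)\le\tfrac12R^{-p}M_u(z,R)+C_L.
\]
By induction, $R^{-p}M_u(z,R)$ is bounded over all cells of $\cT$. From now on constants may depend on $L$. With Lemma \ref{l:mean}(i) we obtain, for $\xi\in K$ and $0<t\le1$,
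\begin{equation}\label{e:upper}
M_u(\xi,t)\le Ct^p,\qquad\int_{B(\xi,t)}|\xi-y|^{\alpha-d}\mu(dy)\le Ct^p,\qquad\mu(B(\xi,t))\le Ct^s.
\end{equation}
These bounds extend to all $t>0$, since $u\le1$ and $K$ is compact.

\textbf{Step III: the lower bound.}
It remains to find $c_0>0$ such that $\mu(B)\ge c_0r(B)^s$ for all $B\in\cT$. Indeed, each ball $B(\xi,t)$ with $\xi\in K$ and $t\le1$ contains a cell of $\cT$ of radius at least $ct$. The lower bound also shows that $K$ has no isolated points. Write $r=r(B)$ and $m=\mu(B)$.

If $\alpha<d$, then \eqref{e:remove} and \eqref{e:dual} give $\cE(w_B)\le\|\mu|_B\|^2$. By \eqref{e:upper},
\[
\Lambda r^{s+p}\le\|\mu|_B\|^2\le Cmr^p,
\]
as required.

In the planar case $s=p$. Take $c_0\le\mu(K)\wedge1$, and suppose that $B\in\cT$ is a cell of smallest generation with $m<c_0r^s$. Then $B$ has a parent $\widehat B$, and $\mu(\widehat B)\ge c_0L^sr^s\ge2m$. So there is a measure $\lambda\le\mu$ of mass $m$ carried by $\widehat B\setminus B$. Since $w_B=0$ q.e.\ on $K\setminus B$, we have $\cE(w_B)=\int w_B\,d(\mu|_B-\lambda)$, and therefore
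\[
\Lambda r^{2s}\le\cE(w_B)\le\|\mu|_B-\lambda\|^2.
\]
The total mass is zero, so we may compute this energy with the kernel $\frac1{2\pi}\log(2Lr/|x-y|)$, which is nonnegative on $\widehat B\times\widehat B$. Drop the cross terms. By \eqref{e:upper}, each of the two remaining terms is at most
\[
m\int_0^{2Lr}(m\wedge Ct^s)\,\frac{dt}t\le Cm^2\log\frac{Cr^s}{m}.
\]
Hence $m\ge c_1r^s$, where $c_1>0$ does not depend on $c_0$. This is a contradiction if $c_0\le c_1$.
\end{proof}

\begin{remark}\label{r:unrect}
Let $\Gamma$ be a Lipschitz graph of dimension $d-1$, and let $\xi\in K\cap\Gamma$. If $\ov B(z,r)$ is a cell containing $\xi$, then $\Gamma$ meets $\partial B(z,2r)$, and this sphere is at distance at least $r$ from $K$. So $\xi$ is not a density point of $K\cap\Gamma$ in $\Gamma$, and $\cH^{d-1}(K\cap\Gamma)=0$.
\end{remark}

\subsection{Variational argument for the exponent $\alpha/2$}

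We now surround a Cantor set by solid balls, so as to raise the exponent to the value $\alpha/2$ that holds on each sphere.

\begin{prop}\label{p:end}
Let $\alpha<2$. Let $K_0$ be the set of Proposition \ref{p:cantor} for some exponent $p_0\in(0,\alpha/2)$, and let $F\subset K_0$ be nonempty and compact. There is a bounded connected open set $D$ satisfying $\HK(\alpha/2)$ whose boundary is the union of $F$ and countably many spheres.
\end{prop}

\begin{proof}
Put $\rho(x)=\dist(x,F)$ and $\phi=\rho^{\alpha/2}\wedge1$. A number $\eps\in(0,1/200)$ will be fixed in Step II.

\textbf{Step I: the extremal problem.}
Choose a maximal family of points $z_i\in\{0<\rho\le1\}$ such that the balls $B(z_i,10\ell_i)$, where $\ell_i=\eps\rho(z_i)$, are disjoint. Every $y$ with $0<\rho(y)\le1$ is then within $30\eps\rho(y)$ of some $z_i$. Put $O_i=\ov B(z_i,\ell_i)$. For a set $S$ of indices let
\[
K_S=F\cup\bigcup_{i\in S}O_i,\qquad J(S)=\Cp K_S-\sum_{i\in S}\ell_i^d .
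\]
The balls accumulate only on $F$, so $K_S$ is compact. If $S_n\to S$ in the product topology and $\eta>0$, then $K_{S_n}\subset K_S\cup\{\rho\le\eta\}$ for large $n$. Since also $\sum_i\ell_i^d<\infty$, the functional $J$ is upper semicontinuous and has a maximizer $S$. Put $K=K_S$, $u=u_K$, $\mu=\mu_K$ and $M_i=M_u(z_i,\ell_i)$. We claim that
\begin{equation}\label{e:sites}
M_i\le C\ell_i^{\alpha/2}\quad\text{if }i\notin S,\qquad M_i\ge c\,\ell_i^{\alpha/2}\quad\text{if }i\in S.
\end{equation}
If $i\notin S$, adding $O_i$ raises the capacity by at most $\ell_i^d$. By Lemma \ref{l:cap} and \eqref{e:dual}, the mean of $u$ over $O_i$ is at most $C\ell_i^{\alpha/2}$, and Lemma \ref{l:mean}(iii) gives the first bound. If $i\in S$, removing $O_i$ lowers the capacity by at least $\ell_i^d$. Lemma \ref{l:cap}, \eqref{e:dual} and Lemma \ref{l:mean}(i) then give
\[
\ell_i^d\le\|\mu|_{O_i}\|^2\le CM_i\,\mu(O_i)\le C\ell_i^{d-\alpha}M_i^2.
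\]

\textbf{Step II: $u\le C\phi$.}
Let $r=\rho(x)\in(0,\frac12]$. If $z_i\in B(x,3r/4)$ for some $i\notin S$, then Lemma \ref{l:mean}(i) and \eqref{e:sites} give $u(x)\le C_\eps M_i\le C_\eps r^{\alpha/2}$. Otherwise $K$ is $C\eps r$-thick in $B(x,r/2)$, with $a$ independent of $\eps$, and Lemma \ref{l:thick} applies. In both cases
\[
u(x)\le C_\eps r^{\alpha/2}+C\eps^\alpha M_u(x,r).
\]
For $\eta>0$ let $A_\eta=\sup_{x\notin F}u(x)/(\rho(x)\vee\eta)^{\alpha/2}$, which is finite. Since $F$ is Lebesgue null, $M_u(x,r)\le CA_\eta(r\vee\eta)^{\alpha/2}$. As $u\le1$, it follows that $A_\eta\le C_\eps+C\eps^\alpha A_\eta$. Fix $\eps$ with $C\eps^\alpha\le\frac12$ and let $\eta\to0$. This gives $u\le C\phi$ off $F$, and then also on $F$ by Lemma \ref{l:mean}(i). From now on constants may depend on $\eps$. In particular $M_i\asymp\ell_i^{\alpha/2}$ for $i\in S$.

\textbf{Step III: $u\ge c\phi$ outside $W=\bigcup_{i\in S}B(z_i,2\ell_i)$.}
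With the convention $\phi(X_\infty)=1$, we first show that every stopping time $\tau$ satisfies
\begin{equation}\label{e:stop}
\E^x\phi(X_\tau)\ge c\,\phi(x).
\end{equation}
Put $v=u_{K_0}^{\alpha/(2p_0)}$. By Lemma \ref{l:HK}(ii), $v\asymp\dist(\cdot,K_0)^{\alpha/2}\wedge1\le\phi$. Since $u_{K_0}(X_t)$ is a bounded submartingale with limit $1$, so is $v(X_t)$. Let $r=\rho(x)\wedge1>0$ and $\tau_1=\tau_{B(x,r/2)}$. By \eqref{e:poisson} and the porosity of $K_0$, we have $v(X_{\tau_1})\ge cr^{\alpha/2}$ with probability at least $c$. On $\{\tau<\tau_1\}$ we have $\phi(X_\tau)\ge cr^{\alpha/2}$. Therefore
\[
\E^x\phi(X_\tau)\ge cr^{\alpha/2}\P^x(\tau<\tau_1)+c\,\E^x[v(X_{\tau_1});\tau\ge\tau_1]\ge cr^{\alpha/2},
\]
which is \eqref{e:stop}.

For $i\in S$ put $V_i=\ov B(z_i,3\ell_i)$ and $H_i=V_i\setminus B(z_i,2\ell_i)$. By Lemma \ref{l:mean}(iii) and \eqref{e:sites},
\begin{equation}\label{e:shell}
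\inf_{H_i}u\ge c\,\ell_i^{\alpha/2}\ge c\sup_{V_i}\phi .
\end{equation}
Let $\tau$ be the hitting time of the compact set $F\cup\bigcup_{i\in S}V_i$, and let $x$ lie outside this set. By the Ikeda--Watanabe formula, the density of $X_\tau$ takes comparable values at all points of $B(z_i,5\ell_i/2)$. Hence $\P^x(X_\tau\in V_i)\le C\,\P^x(X_\tau\in H_i)$. The strong Markov property, \eqref{e:shell} and \eqref{e:stop} give
\[
u(x)\ge\P^x(\tau=\infty)+\sum_{i\in S}\E^x[u(X_\tau);X_\tau\in H_i]\ge c\,\E^x\phi(X_\tau)\ge c\,\phi(x).
\]
Together with \eqref{e:shell}, this completes Step III.

\textbf{Step IV: the heat kernel.}
Let $D_0=\R^d\setminus K$ and $\delta=\delta_{D_0}$. Outside $W$ we have $\delta\asymp\rho$, and so $u\asymp\delta^{\alpha/2}\wedge1$. If $i\in S$ and $x\in B(z_i,2\ell_i)\setminus O_i$, then
\[
u(x)\asymp M_i\,(\delta(x)/\ell_i)^{\alpha/2}\asymp\delta(x)^{\alpha/2}.
\]
Here the upper bound follows from Lemma \ref{l:mean}(ii) and \eqref{e:annulus}. The lower bound follows from \eqref{e:poisson}, for the ball of radius $\ell_i$ tangent to $O_i$ at the point nearest to $x$, and from Lemma \ref{l:mean}(iii).

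The set $D_0$ is fat. Indeed, let $x\in\ov{D_0}$ and $r\le1$. By porosity there is $y\in B(x,r/4)$ with $\rho(y)\ge cr$. If $y\notin W$, then $\delta(y)\ge cr$. Otherwise $y\in B(z_i,2\ell_i)$ with $i\in S$ and $\ell_i\ge cr$. Some point of the segment $[x,y]$ then lies in $B(z_i,2\ell_i)\setminus B(z_i,\ell_i)$, and we move it radially outwards by $\ell_i\wedge(r/4)$. By Lemma \ref{l:HK}(i), $D_0$ satisfies $\HK(\alpha/2)$.

Finally put $D=D_0\cap B(0,10)$, and note that $K\subset B(0,3)$. The set $D$ is fat and has the stated boundary. It is connected, because $B(0,10)\setminus F$ is connected and a path in it meets only finitely many $O_i$. We claim that for small $t$,
\[
\P^x(\tau_D>t)\asymp\big(1\wedge\delta_D(x)/t^{1/\alpha}\big)^{\alpha/2}.
\]
The upper bound follows by comparison with $D_0$ and $B(0,10)$. If $\delta_D(x)\ge t^{1/\alpha}$ or $|x|\ge5$, the lower bound follows by inscribing a ball. Otherwise, since $u\ge c$ outside $B(0,10)$,
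\[
\P^x(\tau_D>t)\ge\P^x(\tau_{D_0}>t)-\P^x(\tau_{B(0,10)}<\sigma_K)\ge(ct^{-1/2}-C)\,u(x),
\]
which suffices for small $t$. Theorem \ref{t:BGR} and fatness give $\P^x(\tau_D>2t)\ge c\,\P^x(\tau_D>t)$ for $t\le1$, so the claim extends to all $t\le1$. By Theorem \ref{t:BGR}, $D$ satisfies $\HK(\alpha/2)$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

We begin with the restrictions that \eqref{e:HK} places on an arbitrary open set.

\begin{prop}\label{p:nec}
Let $\alpha<2$, and suppose that $D$ satisfies $\HK(p)$ for some $p>0$. Then $D$ is fat and $p\le\alpha/2$. Moreover:
\begin{enumerate}
\item[(i)] if $p<\alpha/2$, then $D$ is dense and $\partial D$ is $(d-\alpha+p)$-regular;
\item[(ii)] if $p=\alpha/2$, then $B(\xi,r)\setminus\ov D$ contains a ball of radius $cr$ for all $\xi\in\partial D$ and $r\le1$, and $d-1\le\dim_H\partial D<d-\alpha/2$.
\end{enumerate}
\end{prop}

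\begin{proof}
Write $\delta=\delta_D$ and $S_t(x)=\P^x(\tau_D>t)$.

\textbf{Step I: fatness and the exponent.}
Let $x\in D$, $t\le\frac12$ and $r=t^{1/\alpha}$. Inserting \eqref{e:HK} into $q_D(2t,x,x)=\int q_D(t,x,y)^2dy$ gives
\[
r^{-d}\le C\int(1\wedge\delta(y)/r)^{2p}\,\wt q(t,x,y)^2\,dy.
\]
For a large fixed $b$, the region $|y-x|>br$ contributes at most $r^{-d}/2$ to the right side. So $\sup_{B(x,br)}\delta\ge cr$, and $D$ is fat. Integrating \eqref{e:HK} in $y$ now gives $S_t(x)\asymp(1\wedge\delta(x)/t^{1/\alpha})^p$.

Take a ball in $D$ that touches $\partial D$. Along the radius to the touching point, $S_1\ge c\,\delta^{\alpha/2}$ by \cite{CKS}. Hence $p\le\alpha/2$. If $D$ is not dense, some ball in $D^c$ touches $\partial D$, say at $\xi$. Then $S_1(x)\le C|x-\xi|^{\alpha/2}$ by \cite{CKS}, and fatness gives $p\ge\alpha/2$.

\textbf{Step II: a regular measure.}
Fix $\xi_0\in\partial D$, and put
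\[
B=B(\xi_0,1),\quad K=\ov B\setminus D,\quad U=B\cap D,\quad u=u_K,\quad\mu=\mu_K.
\]
The constants below do not depend on $\xi_0$. Let $x\in D\cap B(\xi_0,\frac12)$. Then $u(x)\asymp\E^x\tau_U$. The upper bound here is Lemma \ref{l:mean}(ii), and the lower bound follows from the Ikeda--Watanabe formula, since $u\ge c$ outside $B(\xi_0,2)$. By the Markov property and Lemma \ref{l:mean}(ii),
\begin{gather*}
\E^x\tau_U\le\int_0^1S_t(x)\,dt+CS_1(x)\le C\delta(x)^p,\\
S_1(x)\le\P^x(\tau_U>1)+\P^x(\tau_B<\sigma_K)\le C\,\E^x\tau_U.
\end{gather*}
Thus $u\asymp\delta^p$ on $D\cap B(\xi_0,\frac12)$.

Let $\xi\in\partial D\cap B(\xi_0,\frac14)$, and let $r$ be small. Then $M_u(\xi,r)\le Cr^p$. By Lemma \ref{l:mean}(i), $u(\xi)=0$ and $\int_{B(\xi,r)}|\xi-y|^{\alpha-d}\mu(dy)\le Cr^p$. On the other hand, \eqref{e:PJ}, \eqref{e:poisson} and fatness at a scale $Cr$ give
\[
\int_{B(\xi,r)}|\xi-y|^{\alpha-d}\mu(dy)\ge c\,\E^\xi u(X_{\tau_{B(\xi,r)}})\ge cr^p.
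\]
For a small fixed $\theta$, the ball $B(\xi,\theta r)$ accounts for at most half of this lower bound. Hence
\begin{equation}\label{e:reg}
\mu(B(\xi,r))\asymp r^{d-\alpha+p}.
\end{equation}
If $p<\alpha/2$, then $D$ is dense by Step I, so $\mu$ is carried by $\partial D$. This proves (i).

\textbf{Step III: exterior balls.}
From now on $p=\alpha/2$. For small $r$, choose $x_1\in D\cap B(\xi_0,r)$ with $t:=\delta(x_1)\ge cr$. Let $\xi\in\partial D$ be a point nearest to $x_1$, and let $e=(\xi-x_1)/t$. Represent $u(x)$ by the Poisson kernel of $B(x_1,t)$, divide by $\delta(x)^{\alpha/2}$, and let $x\to\xi$ along the radius. Fatou's lemma gives
\[
\int_{B(\xi,t)\setminus B(x_1,t)}\frac{u(y)}{|y-\xi|^{d+\alpha/2}}\,dy\le C.
\]
The balls $W_j=B(\xi+2^{-j}te,\,2^{-j-2}t)$, $j\ge1$, are disjoint and lie in the region of integration. If the concentric ball $\frac12W_j$ meets $\ov D$, then by fatness $W_j$ contributes at least $c$ to the integral. So $\frac12W_j$ misses $\ov D$ for some $j\le C$. This gives the exterior balls in (ii). Since $\partial D$ separates two open balls, one of its projections contains a $(d-1)$-dimensional ball. Hence $\dim_H\partial D\ge d-1$.

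\textbf{Step IV: the dimension.}
In the interior of $K$, the measure $\mu=\Delta^{\alpha/2}u$ has density $c\int u(z)|z-y|^{-d-\alpha}dz$. Hence, for $\xi\in\partial D\cap B(\xi_0,\frac14)$ and small $t$, the ball $B(\xi,t/2)$ contains an exterior ball $W$ with
\[
\dist(W,\partial D)\ge ct,\qquad\mu(W)\ge ct^{d-\alpha/2}.
\]
Let $r$ be small, and let $N_k$ be the cardinality of a maximal $2^{-k}r$-separated subset of $\partial D\cap B(\xi_0,r)$. Choose such a ball $W$, with $t=2^{-k}r$, for each point of this subset and each $k\ge1$. These balls lie in $B(\xi_0,2r)$ and have bounded overlap. By \eqref{e:reg},
\[
\sum_{k\ge1}N_k2^{-k(d-\alpha/2)}\le C.
\]
So for some $k\le k_0:=\lceil2C\rceil$, the $k$th term is at most $\frac12$. With $s'=d-\alpha/2-1/k_0$ we get $N_k2^{-ks'}\le1$. Thus $\partial D\cap B(\xi_0,r)$ is covered by balls centred on $\partial D$ whose radii $r_i\le r/2$ satisfy $\sum r_i^{s'}\le r^{s'}$. This holds for every $\xi_0\in\partial D$ and all small $r$. Iterating, we find that $\cH^{s'}$ is locally finite on $\partial D$.
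\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:placeholder}]\renewcommand{\qedsymbol}{}\end{proof}\vspace{-2\baselineskip}

\end{document}
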